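\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Bern}{Bern}

\title{The Information-Theoretic Detection Threshold\\ for Sparse Graphs on an Arbitrary Latent Space}
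\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many vertices are needed to distinguish a latent space graph from an Erd\H{o}s--R\'enyi graph of the same density. The latent space is arbitrary, and no symmetry, smoothness or rank condition is imposed. It is enough that expected degrees are equal and at most $n^{1/2-\eps}$, and that edge probabilities are at most a constant times the density. The threshold is the least of three quantities. Two come from signed triangles and signed four-cycles. The third is a ratio of information to energy over couplings of a single latent position. The exponent $1/2$ is optimal: the formula fails at every average degree $np\gg\sqrt n$. The theorem also applies to denser graphs with weak signal. It removes the logarithmic gap in the detection threshold of Mao, Wein and Zhang for planted dense cycles of polynomial bandwidth and bounded density ratio, and it proves the spectral conjecture of Mao, Wu and Xu for a wide range of Lipschitz kernels.
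\end{abstract}

\tableofcontents

\section{Introduction}

In a latent space graph, every vertex has a hidden position, and two vertices are joined with a probability that depends on their positions. Small-world networks, random geometric graphs and stochastic block models are all of this kind. The first statistical question about such a model is whether the positions leave any visible trace, that is, whether the graph can be told apart from an Erd\H{o}s--R\'enyi graph.

The question has been answered one latent space at a time. For a dense cycle of bandwidth $n\tau$ and edge-wise signal-to-noise ratio $\lambda$, Mao, Wein and Zhang \cite{MWZ24} located the threshold between $n\tau\lambda\asymp1$ and $n\tau\lambda\asymp\log n$. Their test is an exhaustive search, and low-degree polynomials need a much stronger signal \cite{MWZ23}. For threshold graphs on a high-dimensional sphere, in contrast, the signed triangle count is optimal \cite{BDER,DMSWX1,DMSWX2,HMS}. Mao, Wu and Xu \cite{MWX} proved the same for smooth kernels and conjectured that the cubic trace of the kernel always gives the threshold on the sphere. Luo \cite{Luo} found counterexamples. He showed that dense polynomial kernels of bounded degree on the sphere have three scales: triangles, four-cycles, and a search scale involving the dimension. Huang and Li \cite{HL} showed that the two cycle counts suffice for further families of spherical kernels. For a fixed block model of bounded degree, Neeman and Netrapalli \cite{NN} and Banks, Moore, Neeman and Netrapalli \cite{BMNN} gave a variational condition that suffices for contiguity.

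Each of these lower bounds relies on its own latent space, through arcs of the circle, spherical analysis, or Laplace's method on a fixed simplex. There is a general bound, obtained by revealing latent positions \cite{LR,BB}, but it is often far from tight; see the discussion in \cite{MWX}. In this work we give one formula for the threshold that holds on every latent space, and we find the range of average degrees in which it is valid.

\subsection{Problem setup}

Let $(\Omega,\pi)$ be a probability space and $W:\Omega^2\to[0,1]$ a symmetric measurable function with
\begin{equation}\label{eq:regular}
\int W(x,y)\,\pi(dy)=p\in(0,1/2]\qquad\text{for all }x\in\Omega .
\end{equation}
Thus the expected degree of a vertex says nothing about its position. All of $\Omega,\pi,W,p$ may depend on $n$.

\begin{definition}[Models $\cP$ and $\cQ$]
Under $\cP$, positions $z_1,\dots,z_n$ are drawn i.i.d.\ from $\pi$, and then $A_{ij}\sim\Bern(W(z_i,z_j))$ independently for $i<j$. Only $A$ is observed. Under $\cQ$, the graph $A$ has law $G(n,p)$.
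\end{definition}

\begin{definition}[Detection]
Strong detection is possible if $\TV(\cP,\cQ)\to1$. Weak detection is impossible if $\TV(\cP,\cQ)\to0$.
\end{definition}

The standardized kernel is $K:=(W-p)/\sqrt{p(1-p)}$. We also view it as an operator on $L^2(\pi)$, so \eqref{eq:regular} reads $K1=0$. Put $t_\ell:=\tr K^\ell$ and
\[
h:=\|K\|_\infty^2,\qquad \sigma^2:=\sup_x\|K(x,\cdot)\|_2^2,\qquad
\kappa:=h+\E\sup_x\sum_{j=1}^nK(x,z_j)^2 ,
\]
where suprema are essential suprema. Note that $n\sigma^2\le\kappa\le(n+1)h$.

\begin{definition}[Coupling ratio]
Let
\[
\Psi=\Psi(K):=\sup_\nu\frac{\big|\E[K(x,y)K(x',y')]\big|}{\KL(\nu\,\|\,\pi\otimes\pi)} ,
\]
where $(x,x')$ and $(y,y')$ are independent with law $\nu$. The supremum is over couplings $\nu$ of $\pi$ with itself for which the denominator is positive and finite.
\end{definition}

The numerator measures how well two correlated assignments of positions agree about an edge. The denominator is the information per vertex needed to correlate them. Up to normalization and the absolute value, $\Psi$ is the functional introduced for finite block models in \cite{NN,BMNN}. Like $t_3$ and $t_4$, it is a function of the kernel alone.

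\subsection{Main results}

\begin{theorem}[Detection threshold]\label{thm:main}
Fix $B\ge1$ and $\eps\in(0,1/2)$. Suppose that \eqref{eq:regular} holds, that $W\le Bp$, and that
\begin{equation}\label{eq:dilute}
h\kappa\le n^{-\eps}.
\end{equation}
Condition \eqref{eq:dilute} is automatic for large $n$ if $np\le n^{1/2-\eps}$. With $1/0=\infty$, define
\[
n_*:=\min\Big\{\frac1{|\tr K^3|^{2/3}},\ \frac1{(\tr K^4)^{1/2}},\ \frac1{\Psi(K)}\Big\}.
\]
\begin{itemize}
\item If $n/n_*\to0$, then weak detection is impossible. This part does not need $W\le Bp$.
\item If $n/n_*\to\infty$, then strong detection is possible.
\end{itemize}
\end{theorem}

\begin{proof}
If $W\le Bp$, then $h\le2B^2p$. So $np\le n^{1/2-\eps}$ gives $h\kappa\le8B^4n^{-2\eps}$. The first claim follows from Theorem~\ref{thm:lower}. The second follows from Theorem~\ref{thm:upper}, since \eqref{eq:dilute} implies $h\le1$ and $nh\sigma^2\le1$.
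\end{proof}

The three-scale picture that Luo found for polynomial kernels on the sphere is therefore a general fact about sparse graphs, once the third scale is defined by $\Psi$. For block models, the theorem says that the second moment condition of \cite{NN,BMNN}, together with two cycle counts, is both sufficient and necessary up to constants. The constants do not depend on the number of communities, their sizes, or the pattern of connections.

The restriction on the degree cannot be weakened beyond the $\eps$.

\begin{theorem}[Optimality of the range]\label{thm:range}
Let $n^{-1/2}\ll p\le1/2$. There are functions $W\le2p$ satisfying \eqref{eq:regular} for which $n/n_*\to0$ and strong detection is possible.
\end{theorem}

We give one application in low dimension and one in high dimension. In both, the graph may be dense.

\begin{corollary}[Planted dense geometry]\label{cor:cycle}
Let $\Omega$ be a metric space in which every closed ball of radius $s$ has measure $V(s)$, where $V(2s)\le DV(s)$ for a constant $D$. Let $W$ equal $p_1$ on pairs at distance at most $r$, and $p_0<p_1$ on other pairs. Put $\tau:=V(r)$ and $\lambda:=\frac{(p_1-p_0)^2}{p(1-p)}$. Suppose $n^{\eps-1}\le\tau\le1/2$ and $p\le 1/2$.
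\begin{itemize}
\item If $n\tau\lambda/\log(1/\tau)\to0$, then weak detection is impossible.
\item If $n\tau\lambda/\log(1/\tau)\to\infty$ and $p_1=O(p)$, then strong detection is possible.
\end{itemize}
\end{corollary}

On the circle this is the planted dense cycle. The corollary closes the logarithmic gap for detection in \cite{MWZ24} throughout the phase diagram drawn there.

\begin{corollary}[Lipschitz kernels]\label{cor:sphere}
Let $\pi$ be uniform on $S^{d-1}$ and $W(x,y)=w(\ip xy)$, where $w$ is $\ell$-Lipschitz and $p$ is bounded away from $0$ and $1$. Suppose $\ell^2\le d\,n^{-1/2-\eps}$ and $n\ell^2d^{-3/2}\to0$. Then weak detection is impossible if $n^3t_3^2\to0$, and strong detection is possible if $n^3t_3^2\to\infty$.
\end{corollary}

This is the conjecture of \cite{MWX} for these kernels. At the critical dimension $d\asymp n^{3/4}\ell^{3/2}$ predicted there, our hypotheses allow $n^{-1/2}\ll\ell\le d^{1/3-\eps'}$. The results of \cite{MWX} treat rescaled smooth kernels with $\ell\le d^{1/12-\eps'}$.

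\begin{remark}
We do not determine the critical constant, and we do not treat recovery or unequal expected degrees. Threshold graphs without noise violate \eqref{eq:dilute}, as do some kernels in \cite{Luo,HL}, so those results are not special cases of ours. The test associated with $\Psi$ is not computationally efficient.
\end{remark}

\subsection{Technical contributions}

The conditional second moment method, as used in \cite{BMNN,MWZ24}, conditions on the empirical distribution of the positions being close to $\pi$. On a general latent space, $n$ points need not be close to $\pi$ in any useful sense. We instead bound the KL divergence by an energy minus an entropy for two posterior samples (Lemma~\ref{lem:second}). We then expose the pairs of positions one at a time. Vertex exposure was used for geometric graphs in \cite{BBN}, and pairs of posterior samples in \cite{MWX}.

Two difficulties remain. First, the energy and the entropy both contain a term of order $n^2\|K\|_2^4$. This term may be polynomially large, and it has to cancel up to $o(1)$. We cancel it by measuring entropy relative to a martingale. Triangles and four-cycles then appear as moments of that martingale (Lemma~\ref{lem:cycles}). Second, the conditional law of the next pair is not a coupling, so $\Psi$ does not apply to it. Lemma~\ref{lem:marginals} restores the marginals by repeatedly conditioning on a sparse random set of vertices. This step draws on the sampling method of \cite{GGR} and on correlation rounding \cite{RT}.

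For the upper bound, we must turn an arbitrary coupling into a test. We generate two graphs from coupled positions and show that one of them has a large likelihood ratio (Lemma~\ref{lem:two}). The same term of order $n^2\|K\|_2^4$ appears as an error here. We avoid it by showing that a nearly optimal coupling can be localized to few vertices (Lemma~\ref{lem:local}).

\paragraph{Notation.}
Constants $c,C>0$ are absolute unless a dependence is indicated. Let $\Pi:=\pi\otimes\pi$. Measures on $\Omega^2$ are identified with their $\Pi$-densities, integrals are against $\Pi$ by default, and $\KL(\nu):=\int\nu\log\nu$. For $u=(x,x')$ and $v=(y,y')$, put
\[
H(u,v):=K(x,y)K(x',y'),\qquad H_u:=H(u,\cdot),\qquad q(f):=\ip f{Hf}.
\]
Then $|H|\le h$, $\|H_u\|_2\le\sigma^2$, $\|H\|_\op=\|K\|_\op^2$ and $\tr H^\ell=t_\ell^2$. The operator $H$ annihilates functions of one coordinate. Also $\Psi=\sup_\nu|q(\nu)|/\KL(\nu)$, which is at most $2h$ by Pinsker's inequality. Inside a product of operators, a function stands for multiplication by it. We write $\Ent$ for Shannon entropy and $\ent(\theta)$ for the entropy of $\Bern(\theta)$.

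\section{Lower bound for detection}

This section proves the following nonasymptotic bound.

\begin{theorem}\label{thm:lower}
For each $\eps\in(0,1/2)$ there are $c_\eps>0$ and $n_\eps$ with the following property. If $n\ge n_\eps$, conditions \eqref{eq:regular} and \eqref{eq:dilute} hold, and $n\Psi\le c_\eps$, then
\[
\TV(\cP,\cQ)\le C\big(n^{3/2}|t_3|+n^2t_4+n^{-\eps/6}\big).
\]
\end{theorem}

\subsection{Admissible functions}

Let $\varphi(x):=|x|\log(1+|x|)$ and $\cE(f):=\int\varphi(f)$. The function $\varphi$ is convex, $\varphi(x)\le x^2$, and $\varphi(tx)\le t^2\varphi(x)$ for $t\ge1$. Hence $\cE(f+g)\le2\cE(f)+2\cE(g)$. On $[-1,\infty)$ we have $\varphi(x)\asymp(1+x)\log(1+x)-x$, so $\KL(\nu)\asymp\cE(\nu-1)$ for probability densities $\nu$. Young's inequality gives
\begin{equation}\label{eq:young}
|xy|\le\varphi(y)+e^{|x|}-1-|x|\le\varphi(y)+2(\cosh x-1).
\end{equation}

Call $f:\Omega^2\to\mathbb R$ \emph{admissible} if all row integrals $\int|f(x,x')|\,\pi(dx')$ and all column integrals $\int|f(x,x')|\,\pi(dx)$ are at most $1$. By Cauchy--Schwarz,
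\begin{equation}\label{eq:schur}
\int|H_u|\,|f|\le\sigma^2\qquad\text{for admissible }f .
\end{equation}

\begin{lemma}\label{lem:bilinear}
\begin{enumerate}
\item[(a)] If $f\ge0$ is admissible, there is a coupling $\nu$ with $H\nu=Hf/2$ and $\KL(\nu)\le C\cE(f)$.
\item[(b)] If $f,g$ are admissible, then $|\ip f{Hg}|\le C\Psi\,(\cE(f)+\cE(g))$.
\item[(c)] $\|K\|_\op^2\le\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\alpha(x)$ and $\beta(x')$ be the row and column integrals of $f$. Then $\nu:=1+\frac12(f-\alpha-\beta+\int f)$ is a coupling and $H\nu=Hf/2$. The entropy bound follows from Jensen's inequality.

(b) By taking positive and negative parts, we may assume $f,g\ge0$. Part (a) gives $|q(f)|\le C\Psi\cE(f)$. Now use $\ip f{Hg}=2q(\frac{f+g}2)-\frac12q(f)-\frac12q(g)$.

(c) Let $\phi$ be a unit eigenfunction with eigenvalue $\lambda\ne0$. It is bounded and has mean zero. For small $t>0$, the coupling $\nu=1+t\,\phi\otimes\phi$ has $q(\nu)=t^2\lambda^2$ and $\KL(\nu)\le t^2$.
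\end{proof}

\subsection{An entropic second moment method}

We start with some reductions. Averaging $K$ over the cells of a finite partition of $\Omega$ preserves \eqref{eq:regular}. It does not increase $h$ or $\kappa$, by Jensen's inequality. It does not increase $\Psi$, because a coupling of cells lifts to a step function with the same energy and entropy. Along suitable partitions the averaged kernels converge in $L^2$, so the traces and the graph laws converge for fixed $n$. Thus we may assume that $\Omega$ is finite.

We may also assume $n\Psi\le1$ and $\delta:=n^2t_4\le1$. If $h<1/n$, we increase $h$ to $1/n$, which preserves \eqref{eq:dilute}. For the rest of the section, $n$ is large in terms of $\eps$, and
\[
\eta:=n^{-\eps/2},\qquad\gamma:=\eta^{1/4}.
\]
By \eqref{eq:dilute}, Lemma~\ref{lem:bilinear}(c) and H\"older's inequality for Schatten norms,
\begin{equation}\label{eq:basic}
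h\le\sqrt\eta,\qquad n\sigma^4\le nh\sigma^2\le\eta,\qquad\|H\|_\op\le1/n,\qquad\|HfH\|_\HS\le\|f\|_\infty\,\delta/n^2 .
\end{equation}

Let $\mathcal G$ be the event that $\sup_x\sum_jK(x,z_j)^2\le n^{\eps/3}\kappa$. It has probability at least $1-n^{-\eps/3}$. Let $\mu$ be the law of $z$ given $\mathcal G$, and let $\cP'$ be the corresponding law of $A$. Draw $z\sim\mu$, draw $A$ given $z$, and draw $z'$ afresh from the posterior given $A$. Put $u_i:=(z_i,z_i')$. The sequence $u=(u_1,\dots,u_n)$ is exchangeable, and both $z$ and $z'$ have law $\mu$. Let $\nu_n$ be the law of $u$ and define
\[
\Phi:=\E\sum_{i<j}\log\big(1+H(u_i,u_j)\big)-\KL(\nu_n\,\|\,\Pi^n).
\]

\begin{lemma}\label{lem:second}
$\KL(\cP'\|\cQ)\le\Phi+Cn^{-\eps/3}$.
\end{lemma}

\begin{proof}
Let $L_z(A):=\cP(A\mid z)/\cQ(A)$ and $L:=\cP'/\cQ$. Then
\[
\Lambda(z,z'):=\E_\cQ[L_zL_{z'}]=\prod_{i<j}\big(1+H(u_i,u_j)\big).
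\]
The triple $(z,z',A)$ has law $\mu(z)\mu(z')\cQ(A)L_zL_{z'}/L$. Its KL divergence from the probability law $\nu_n(z,z')\cQ(A)L_zL_{z'}/\Lambda$ is nonnegative. This says
\[
\E\log L\le\E\log\Lambda-\KL(\nu_n\|\mu\otimes\mu).
\]
Finally, $\KL(\nu_n\|\mu\otimes\mu)=\KL(\nu_n\|\Pi^n)+2\log\pi^n(\mathcal G)$.
\end{proof}

\subsection{Computations one vertex at a time}

Let $f_k$ be the conditional density of $u_k$ given $u_1,\dots,u_{k-1}$. Almost surely, for every $v$,
\begin{equation}\label{eq:sums}
\sum_k|H(u_k,v)|\le\eta/h,\qquad\sum_k\int|H_v|f_k\le\eta/h .
\end{equation}
Indeed, the first sum is at most $n^{\eps/3}\kappa$ by Cauchy--Schwarz. By exchangeability, $f_k$ is also the conditional density of each $u_j$ with $j\ge k$. So the $k$th term of the second sum is at most $n^{\eps/3}\kappa/(n-k+1)$, and \eqref{eq:dilute} gives \eqref{eq:sums}.

Call a martingale $(X_k)$ started at $0$ \emph{small} if its increments are bounded by $C\sqrt\eta$ and its predictable quadratic variation is bounded by $C\eta$. Let $X^*:=\max_k|X_k|$. Freedman's inequality (Lemma~\ref{lem:freedman}) gives $\Pb(X^*\ge x)\le2e^{-cx/\gamma^2}$ for $x\ge\gamma$. Therefore
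\begin{equation}\label{eq:small}
\E\big[e^{5X^*/\gamma}\one_{X^*>\gamma}\big]\le n^{-100},\qquad
\E\cosh(X_k/\beta)-1\le\frac{\E X_k^2}{\beta^2}+n^{-100}\quad\text{for }\beta\ge\gamma .
\end{equation}

For each $v$, the process
\[
Z_k(v):=\prod_{i<k}\frac{1+H(u_i,v)}{1+Hf_i(v)}
\]
is a positive martingale of mean one. Let $\rho_k(v)$ be this martingale stopped at the first $k$ with $|\log Z_k(v)|>1/2$. Then $\rho_k\in[1/2,2]$, and
\[
\Delta_i:=\rho_{i+1}-\rho_i=m_i\,(H_{u_i}-Hf_i),
\]
where $m_i$ equals $\rho_i/(1+Hf_i)$ before the stopping time and $0$ from then on. The function $m_i$ is determined by $u_1,\dots,u_{i-1}$ and takes values in $[0,3]$. By \eqref{eq:sums}, $\E\|\rho_k-1\|_2^2\le9\eta$.

We split $f_k$ into a bounded part and a spiky part,
\[
b_k:=f_k\one_{f_k\le8},\qquad s_k:=f_k\one_{f_k>8},\qquad\theta_k:=\int s_k ,
\]
and write $\bar f:=\frac1n\sum_kf_k$ and $\bar s:=\frac1n\sum_ks_k$. The entropy relative to the martingale is
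\[
\cD:=\sum_k\E\int\psi(f_k,Z_k),\qquad\psi(f,Z):=f\log(f/Z)-f+Z\ge0 .
\]

\begin{lemma}\label{lem:chain}
There is an absolute constant $C_1\ge1$ such that $a:=C_1(\cD/n+n^{-2})$ satisfies
\begin{gather}
\frac1n\sum_k\E\big[\|b_k-\rho_k\|_2^2+\cE(s_k)+\theta_k\big]\le a,\label{eq:budget}\\
\Phi\le\frac{n^2}2\,\E q(\bar f)-\cD+C(\eta+\gamma na).\label{eq:chain}
\end{gather}
\end{lemma}

\begin{proof}
Write $Z_k(v)=\prod_{i<k}(1+Y_i)$. By \eqref{eq:sums}, the partial sums of the $Y_i$ form a small martingale, and $\sum_iY_i^2\le C\eta$. So $Y^*:=\max_k|\log Z_k(v)|$ satisfies
\begin{equation}\label{eq:stop}
\E\big[e^{4Y^*}\one_{Y^*>1/2}\big]\le n^{-100}.
\end{equation}
If $Y^*\le1/2$, then $\rho_k=Z_k$ and $\varphi(f_k-\rho_k)\le C\psi(f_k,Z_k)$. The same bound holds if $f_k\ge e^{2Y^*+4}$, since then $\log(f_k/Z_k)\ge\frac12\log f_k+2$. In the remaining case, $\varphi(f_k-\rho_k)\le Ce^{4Y^*}$. Hence
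\[
\sum_k\E\,\cE(f_k-\rho_k)\le C(\cD+1/n).
\]
Pointwise, $(b_k-\rho_k)^2+\varphi(s_k)+s_k\le C\varphi(f_k-\rho_k)$. This proves \eqref{eq:budget}.

By the chain rule and $\E\int Z_k=1$,
\[
\Phi=\sum_{i<k}\E\int f_k\log(1+Hf_i)-\cD\le\frac{n^2}2\E q(\bar f)-\frac12\sum_k\E q(f_k)-\cD .
\]
We have $|q(f_k)|\le\|b_k-1\|_2^2/n+3h\theta_k$, and
\begin{equation}\label{eq:bk}
\frac1n\sum_k\E\|b_k-1\|_2^2\le2a+18\eta .
\end{equation}
This gives \eqref{eq:chain}.
\end{proof}

Let $M_0:=\{i:f_i(u_i)>8\}$. We separate the martingale increments according to whether $i\in M_0$. That is, $\frac1n\sum_k\rho_k=1+\rho'+\rho''$ with
\[
\rho':=\sum_i\Big(1-\frac in\Big)m_i\,(H_{u_i}\one_{i\notin M_0}-Hb_i),\qquad
\rho'':=\sum_i\Big(1-\frac in\Big)m_i\,(H_{u_i}\one_{i\in M_0}-Hs_i).
\]
The cycle counts come from $\rho'$.

\begin{lemma}\label{lem:cycles}
For every random function $\zeta$ and every $\beta\in[\gamma,1]$,
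\begin{align}
n^2\,\E|\ip\zeta{H\rho'}|&\le\beta n\,\E\cE(\zeta)+C\delta^2/\beta+n^{-90},\label{eq:cross}\\
n^2\,\E q(\rho')&\le n^3t_3^2+C(\delta^2+\eta+\gamma na).\label{eq:triangle}
\end{align}
\end{lemma}

\begin{proof}
Let $X:=nH\rho'$. For fixed $v$, $X(v)$ is the final value of a martingale with increments bounded by $6n\sigma^4\le6\eta$. Its predictable quadratic variation is at most
\[
n^2\sum_i\int b_i(u)\ip{H_v}{m_iH_u}^2\,\Pi(du)\le8n^2\sum_i\|Hm_iH_v\|_2^2\le72n\sigma^4 ,
\]
so the martingale is small. Integrating over $v$ gives $\E\|X\|_2^2\le8n^2\sum_i\E\|Hm_iH\|_\HS^2\le72\delta^2/n$. Now \eqref{eq:cross} follows from \eqref{eq:young}, applied to $X/\beta$ and $\zeta$, and from \eqref{eq:small}.

For \eqref{eq:triangle}, consider the symmetric trilinear form $T(f,g,e):=\tr(fHgHeH)$. Since $\|fH\|_\HS\le\sigma^2\|f\|_2$,
\begin{equation}\label{eq:T}
|T(f,g,e)|\le\sigma^2\delta n^{-2}\,\|f\|_2\|g\|_\infty\|e\|_\infty .
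\end{equation}
Orthogonality of martingale increments gives
\[
n^2\,\E q(\rho')=\sum_i(n-i)^2\,\E\big[T(b_i,m_i,m_i)-q(m_iHb_i)\big].
\]
Here $|q(m_iHb_i)|\le9n^{-3}\|b_i-1\|_2^2$, so these terms contribute at most $C(\eta+a)$ by \eqref{eq:bk}.

Next, $\|Hf_i\|_2\le8/n+\theta_i$. Together with \eqref{eq:budget}, \eqref{eq:stop} and $a\ge n^{-2}$, this yields
\[
\sum_i\E\big[\|b_i-\rho_i\|_2+\|m_i-\rho_i\|_2\big]\le Cn\sqrt a .
\]
By \eqref{eq:T}, replacing each $T(b_i,m_i,m_i)$ by $T(\rho_i,\rho_i,\rho_i)$ therefore costs at most
\[
C\sigma^2\delta n\sqrt a\le C\delta\sqrt{\eta na}\le C(\delta^2+\eta na).
\]

It remains to expand once more. Since $T(1,1,1)=t_3^2$,
\[
\E T(\rho_k,\rho_k,\rho_k)=t_3^2+\sum_{i<k}\E\big[3T(\Delta_i,\Delta_i,\rho_i)+T(\Delta_i,\Delta_i,\Delta_i)\big].
\]
We have $\|\Delta_i\|_2\le6\sigma^2$ and $\|\Delta_i\|_\infty\le6h$. By \eqref{eq:T} and \eqref{eq:basic}, the cubic term is at most $C\eta^2\delta n^{-4}$ in absolute value. For the quadratic term, let $\Sigma_i(v,v')$ be the conditional covariance kernel of $\Delta_i$. As operators, $0\preceq\Sigma_i\preceq m_iHf_iHm_i$, so $\|\Sigma_i\|_\HS\le C(\delta n^{-2}+\sigma^4\theta_i)$. The conditional mean of $T(\Delta_i,\Delta_i,\rho_i)$ is
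\[
\iint\Sigma_i(v,v')\,H(v,v')\,(H\rho_iH)(v,v')\le Ch\,(\delta n^{-2}+\sigma^4\theta_i)\,\delta n^{-2}.
\]
Using $\delta\le1$ and \eqref{eq:budget}, we get $n^3\,\E T(\rho_k,\rho_k,\rho_k)\le n^3t_3^2+C(\delta^2+\eta+\eta na)$ for all $k$. This proves \eqref{eq:triangle}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

If $\bar s$ were admissible, Lemma~\ref{lem:bilinear} would control what is left of $\bar f$. It need not be admissible, since $z'_1,\dots,z'_{k-1}$ may carry information about $z_k$. The next lemma, proved in Section~\ref{sec:marginals}, shows that the desired bound holds nevertheless.

\begin{lemma}\label{lem:marginals}
If $w$ is a random function with $|w|\le9$ and $\E\|w\|_2^2\le4a$, then
\[
n\,\E|q(w+\bar s)|\le C_\eps(n\Psi+\gamma)\,a .
\]
\end{lemma}

For each $v$, $\rho''(v)$ is the final value of a small martingale, and $\E\|\rho''\|_2^2\le9\sigma^4\sum_i\E\theta_i\le9\eta a$. Put
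\[
w:=\frac1n\sum_k(b_k-\rho_k)+\rho''\one_{|\rho''|\le1},\qquad\zeta:=w+\bar s .
\]
By \eqref{eq:budget}, $w$ satisfies the hypotheses of Lemma~\ref{lem:marginals}, and $\E\cE(\zeta)\le Ca$. We have
\[
\bar f=1+\rho'+\zeta+\rho''\one_{|\rho''|>1}.
\]
All four terms have $L^1$ norm at most $Cn$. The last has expected $L^1$ norm at most $n^{-100}$ by \eqref{eq:small}, so dropping it changes $n^2\E q(\bar f)$ by at most $n^{-90}$. Also $q(1+\rho'+\zeta)=q(\rho')+2\ip\zeta{H\rho'}+q(\zeta)$. Lemmas~\ref{lem:chain}, \ref{lem:cycles} and~\ref{lem:marginals} now give
\[
\Phi\le n^3t_3^2+C\delta^2/\beta+C\eta+\big(C\beta+C_\eps n\Psi+C_\eps\gamma\big)na-\cD .
\]
Recall that $na=C_1(\cD+1/n)$. Choose the absolute constant $\beta$, then $c_\eps$ and $n_\eps$, so that the bracket is at most $1/C_1$. The terms in $\cD$ cancel, and Lemma~\ref{lem:second} gives
\[
\KL(\cP'\|\cQ)\le n^3t_3^2+Cn^4t_4^2+Cn^{-\eps/3}.
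\]
Pinsker's inequality and $\TV(\cP,\cP')\le n^{-\eps/3}$ complete the proof.\qed

\subsection{Restoring the marginals}\label{sec:marginals}

We prove Lemma~\ref{lem:marginals} by approximating $\bar s$ with a constant multiple of an admissible function. We work on a probability space that carries all the auxiliary randomness used below.

Let $\mathcal Z$ be the class of random functions $\zeta$ such that
\[
\E\cE(\zeta)\le a\qquad\text{and}\qquad\sup_u\int|H_u||\zeta|\le\frac\eta{nh}\quad\text{almost surely}.
\]
The second condition holds for admissible functions by \eqref{eq:schur}, and for $\bar s$ by \eqref{eq:sums}. For a random function $X$, define
\[
\|X\|_*:=\sup_{\zeta\in\mathcal Z}\E\int|X||\zeta| .
\]
This is a seminorm. Conditional expectations do not increase it, because $\E[\,|\zeta|\mid\cF]\in\mathcal Z$ whenever $\zeta\in\mathcal Z$.

For a random set $M\subseteq M_0$, put $\xi_M:=\sum_{i\in M}\delta_{u_i}$, so that $H\xi_M=\sum_{i\in M}H_{u_i}$. Put $\theta(M):=\E|M|/n$, which is at most $a$ by \eqref{eq:budget}. Directly from the definition,
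\begin{equation}\label{eq:trivial}
\|H\xi_M\|_*\le\theta(M)\,\eta/h .
\end{equation}

\begin{lemma}\label{lem:step}
Suppose $\theta:=\theta(M)>\gamma ah/\eta$. Then there are a $\sigma$-field $\cF$, a random set $M'\subseteq M$ with $\theta(M')\le\gamma\theta$, and a random function $g\ge0$ such that $g/16$ is admissible, $\E\cE(g)\le Ca$, and
\[
\big\|H\big(\xi_M-ng-\E[\xi_{M'}\mid\cF]\big)\big\|_*\le C\gamma a .
\]
\end{lemma}

\begin{proof}
Since $\theta\ge a/n\ge n^{-3}$, we have $\ent(\theta)\le Ca\log n$.

Let $\tilde u_i:=u_i$ for $i\in M_0$, and let $\tilde u_i$ be a fresh sample from $\Pi$ otherwise. Given $(u_i,\tilde u_i)_{i<k}$, the density of $\tilde u_k$ is $1+s_k-\theta_k$. The chain rule, convexity and \eqref{eq:budget} give
\begin{equation}\label{eq:tilde}
\KL(\mathrm{law}(\tilde u)\,\|\,\Pi^n)\le Cna .
\end{equation}

Let $R$ be the least even integer with $R\ge a/(\theta\gamma^2)$. Then $\gamma^{-2}\le R\le3a/(\theta\gamma^2)$ and $Rh\le3\gamma$. Give each vertex a uniform color in $[R]$, independently of all else, and let $J$ be the set of vertices of color $1$. Put
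\[
y_i:=(\tilde u_i,\one_{i\in M}),\qquad\cF:=\sigma(J,y_J),\qquad\hat g:=\tfrac1n\,\E[\xi_{M\setminus J}\mid\cF].
\]

\paragraph{Step 1: The sample nearly determines $H\xi_M$.}
Let $X:=\sum_{i\in M}(R\one_{i\in J}-1)H_{u_i}$. Given $(u,M)$, the summands of $X(v)$ are independent, centered and bounded by $3\gamma$. Therefore
\[
\E[\cosh(X(v)/\gamma)\mid u,M]\le e^{V(v)},\qquad V(v):=CR\gamma^{-2}\sum_{i\in M}H(u_i,v)^2 .
\]
Where $V\le1$, apply \eqref{eq:young} to $X/\gamma$. Where $V>1$, apply it to $(|X|/\gamma-V)_+$. For $\zeta\in\mathcal Z$ this gives
\[
\frac1\gamma\,\E\int|X||\zeta|\le\E\cE(\zeta)+4\,\E\int V(1+|\zeta|)\le a+CR\gamma^{-2}\theta\eta\le Ca ,
\]
where we used $\int H_u^2(1+|\zeta|)\le2\eta/n$. Since $H\xi_M+X=RH\xi_{M\cap J}$ is $\cF$-measurable,
\begin{equation}\label{eq:noise}
\big\|H(\xi_M-\E[\xi_M\mid\cF])\big\|_*\le2\|X\|_*\le C\gamma a .
\end{equation}

\paragraph{Step 2: The entropy of $\hat g$ is small.}
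For $i\notin J$, let $\ell_i$ be the conditional density of $\tilde u_i$ given $\cF$, and let $g_i\le\ell_i$ be its part on the event $i\in M$. Thus $n\hat g=\sum_{i\notin J}g_i$. Conditioning on $M\cap J$ in addition to $(J,\tilde u_J)$ raises the expected divergence of $\tilde u_{J^c}$ by at most $\Ent(M\cap J\mid J)$. By superadditivity of divergence from a product measure and \eqref{eq:tilde},
\[
\E\sum_{i\notin J}\KL(\ell_i)\le Cna+\Ent(M\cap J\mid J)\le Cna+\frac nR\ent(\theta)\le Cna .
\]
Pointwise, $\varphi(g_i)\le Cg_i+C\varphi(\ell_i-1)$. By convexity, $\E\cE(\hat g)\le C\theta+Ca\le Ca$.

\paragraph{Step 3: Few points lie in heavy rows or columns.}
Let $J'$ be the set of vertices with colors $2,\dots,R/2+1$, and let $\iota$ be the mutual information between $y_J$ and $y_{J'}$ given the coloring. Write $y^{(c)}$ for the part of $y$ with color $c$. The chain rule and the symmetry between colors give
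\[
\frac R2\,\iota\le\sum_{c}I\big(y^{(c)};y^{(1)},\dots,y^{(c-1)}\mid\text{coloring}\big)\le\sum_i\Ent(y_i)-\Ent(y).
\]
The right side is at most the divergence of $y$ from any product law. Taking $(\Pi\otimes\Bern(\theta))^n$ bounds it by $Cna+n\ent(\theta)$. Hence $\iota\le Cna\log n/R$.

Let $S\subseteq\Omega$ be the set of rows of $\hat g$ with integral above $16$. It is $\cF$-measurable. Let $N$ count the $i\in M\setminus J$ with $z_i\in S$, and let $N'$ count those that lie in $J'$. Then
\[
\E N\ge16n\,\E\pi(S),\qquad\E N'\ge\E N/2 .
\]
The law of $z$ has density at most $2$ with respect to $\pi^n$. So if $y_{J'}$ were independent of $y_J$ given the coloring, the conditional mean of $e^{N'}$ given $S$ would be at most
\[
1+2\big(e^{(e-1)n\pi(S)}-1\big)\le e^{4n\pi(S)} .
\]
Lemma~\ref{lem:DV} then gives $\E N'\le4n\E\pi(S)+\iota$, and therefore $\E N\le4\iota$. The same bound holds for the set $S'$ of columns with integral above $16$.

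Let $g$ be $\hat g$ with the rows in $S$ and the columns in $S'$ set to zero. Let $M'$ consist of the $i\in M$ such that $i\in J$, $z_i\in S$ or $z'_i\in S'$. Then $g/16$ is admissible, $\E[\xi_M\mid\cF]=ng+\E[\xi_{M'}\mid\cF]$, and
\[
\theta(M')\le\theta/R+8\iota/n\le C\theta\gamma^2\log n\le\gamma\theta .
\]
Together with \eqref{eq:noise} and Step 2, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:marginals}]
Apply Lemma~\ref{lem:step} repeatedly, starting from $M_0$. After at most $\lceil8/\eps\rceil$ rounds we reach a set $M$ with $\theta(M)\le\gamma ah/\eta$, for which $\|H\xi_M\|_*\le\gamma a$ by \eqref{eq:trivial}. Now substitute backwards. Conditional expectations preserve admissibility and do not increase $\E\cE$ or $\|\cdot\|_*$. We obtain a random function $g$ such that $g/C_\eps$ is admissible, $\E\cE(g)\le C_\eps a$, and $\|H(\xi_{M_0}-ng)\|_*\le C_\eps\gamma a$.

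Next, $X:=H(\xi_{M_0}-n\bar s)$ is pointwise the final value of a small martingale, and $\E\|X\|_2^2\le\sigma^4\sum_i\E\theta_i\le\eta a$. So $\|X\|_*\le C\gamma a$ by \eqref{eq:young} and \eqref{eq:small}. It follows that $n\|H(\bar s-g)\|_*\le C_\eps\gamma a$.

Finally,
\[
q(w+\bar s)=q(w+g)+\ip{2w+g+\bar s}{H(\bar s-g)} .
\]
Lemma~\ref{lem:bilinear} gives $\E|q(w+g)|\le C_\eps\Psi a$. The function $(2w+g+\bar s)/C_\eps$ belongs to $\mathcal Z$, so the second term has expected absolute value at most $C_\eps\gamma a/n$.
\end{proof}

\section{Upper bounds}

We return to a general space $\Omega$ and to $h=\|K\|_\infty^2$.

\begin{theorem}\label{thm:upper}
Suppose that \eqref{eq:regular} holds, $W\le Bp$ for a constant $B$, $h\le1$ and $nh\sigma^2\le1$. If $n^3t_3^2+n^4t_4^2+n\Psi\to\infty$, then $\TV(\cP,\cQ)\to1$.
\end{theorem}

\subsection{Signed cycle counts}

The computation here is standard; compare \cite{BDER,MWX,Luo}. Let $\bar A_{ij}:=(A_{ij}-p)/\sqrt{p(1-p)}$, so that $\E[\bar A_{ij}\mid z]=K(z_i,z_j)$ and $\E[\bar A_{ij}^2\mid z]\le B+1$. For a fixed graph $G$ on $k$ vertices, none isolated, let $N_G$ be the sum of $\prod_e\bar A_e$ over all labeled copies of $G$. Under $\cQ$ it has mean $0$ and variance $O(n^k)$. Under $\cP$, two copies are independent given the positions of their common vertices and the edges among those vertices. By Cauchy--Schwarz,
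\begin{equation}\label{eq:var}
\Var_\cP N_G\le C_{G,B}\sum_{\emptyset\ne J\subseteq V(G)}n^{2k-|J|}V_J,\qquad
V_J:=\E\Big(\E\Big[\prod_{\substack{ij\in E(G)\\ \{i,j\}\not\subseteq J}}K(z_i,z_j)\ \Big|\ z_J\Big]\Big)^2 .
\end{equation}
Write $K_\ell(x,y)$ for the kernel of the operator $K^\ell$.

\begin{lemma}\label{lem:counts}
If $W\le Bp$, $h\le1$ and $n^3t_3^2+n^4t_4^2\to\infty$, then $\TV(\cP,\cQ)\to1$.
\end{lemma}

\begin{proof}
For the four-cycle, $V_J\le t_4$ when $|J|\in\{2,3\}$. When $|J|=1$, we have $V_J=\E K_4(z_1,z_1)^2\le t_4^{3/2}$, because $0\le K_4(x,x)\le\|K\|_\op^2\le t_4^{1/2}$. So the mean is of order $n^4t_4$ and the variance is $O(n^4+n^6t_4+n^7t_4^{3/2})$. By Chebyshev's inequality, the count gives strong detection if $n^2t_4\to\infty$.

For the triangle, $V_J\le t_4$ when $|J|\le2$. The mean is of order $n^3t_3$ and the variance is $O(n^3+n^5t_4)$. This count succeeds if $n^2t_4$ is bounded and $n^3t_3^2\to\infty$. Every subsequence has a further subsequence in one of these two cases.
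\end{proof}

\subsection{Localizing a coupling}

\begin{lemma}\label{lem:atoms}
For every measurable $S\subseteq\Omega$, we have $\|\one_SK\|_\op\le C\sqrt\Psi\,\pi(S)^{1/12}$.
\end{lemma}

\begin{proof}
For $\alpha\in(0,1]$, call $\phi$ an $\alpha$-atom if $|\phi|\le\alpha^{-1/2}$ and its support has measure at most $\alpha$. Then $\phi\otimes\phi$ is admissible and $\cE(\phi\otimes\phi)\le\alpha\log(1+1/\alpha)\le C\alpha^{2/3}$. If $\chi$ is a $\beta$-atom, then $\cE(\alpha^{1/3}\chi\otimes\chi)\le\alpha^{2/3}$. Lemma~\ref{lem:bilinear}(b) gives $\ip\phi{K\chi}^2\le C\Psi\alpha^{1/3}$. By symmetry,
\[
|\ip\phi{K\chi}|\le C\sqrt\Psi\,(\alpha\beta)^{1/12}.
\]
Split a unit vector supported on a set of measure $\alpha$ at the levels $2^{j+1}\alpha^{-1/2}$, $j\ge0$. This writes it as $2\sum_{j\ge0}\phi_j$, where $\phi_j$ is an $(\alpha4^{-j})$-atom. Do this for a unit vector supported on $S$ and for an arbitrary unit vector, and sum the two geometric series.
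\end{proof}

\begin{lemma}\label{lem:local}
There is an absolute constant $C_2$ such that the following holds if $\Psi>C_2\|K\|_\op^2$. There are $a>0$, $\theta\in(0,1]$, a probability density $\nu_1$ with $\theta\nu_1$ admissible, and a coupling $\nu_2$, such that
\[
\theta\,|\ip{\nu_1}{H\nu_2}|\ge c\Psi a,\qquad\theta+\ent(\theta)+\theta\KL(\nu_1)+\KL(\nu_2)\le Ca .
\]
\end{lemma}

\begin{proof}
Take a coupling $\nu$ with $|q(\nu)|\ge\Psi a/2$, where $a:=\KL(\nu)\in(0,\infty)$. Let $a_0$ be a small absolute constant. If $a\ge a_0$, take $\theta=1$ and $\nu_1=\nu_2=\nu$.

Suppose $a<a_0$. The function $f:=(\nu-1)/2\ge-1/2$ is admissible, with $\cE(f)\le Ca$ and $|q(f)|\ge\Psi a/8$. Put $N:=a^{-1/20}$, $f^{\rm hi}:=f\one_{f>N}$ and $f^{\rm lo}:=f-f^{\rm hi}$. Then $\|f^{\rm lo}\|_2^2\le CNa$. We claim that $|q(f^{\rm lo})|\le\Psi a/16$.

Let $S$ be the set of $x$ such that row $x$ or column $x$ of $|f|$ has integral above $1/N$. Jensen's inequality gives $\pi(S)\le CN^2a$. By Lemmas~\ref{lem:atoms} and~\ref{lem:bilinear}(c), every function $e$ supported on $S\times\Omega$ or on $\Omega\times S$ satisfies $\|He\|_2\le C\Psi a^{3/40}\|e\|_2$. So deleting the rows and columns in $S$ changes $q(f^{\rm lo})$ by at most $C\Psi a^{1+1/40}$.

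Write what remains as $s+w$, where $s$ is the part above $1$ and $|w|\le1$. Both $Ns$ and $\sqrt Nw$ are admissible, and $\cE(Ns)+\cE(\sqrt Nw)\le CaN\log N$. By Lemma~\ref{lem:bilinear}(b),
\[
|q(s)|+|\ip s{Hw}|\le C\Psi a\,N^{-1/2}\log N .
\]
Also $|q(w)|\le\|K\|_\op^2\|w\|_2^2\le C\Psi a/C_2$. The claim follows if $a_0$ is small and $C_2$ is large.

Consequently, $|\ip{f^{\rm hi}}{H(f+f^{\rm lo})}|=|q(f)-q(f^{\rm lo})|\ge\Psi a/16$. So either the positive or the negative part of $(f+f^{\rm lo})/2$ is an admissible function $g\ge0$ with $|\ip{f^{\rm hi}}{Hg}|\ge\Psi a/64$. Let $\nu_2$ be the coupling that Lemma~\ref{lem:bilinear}(a) associates with $g$. Put $\theta:=\int f^{\rm hi}$ and $\nu_1:=f^{\rm hi}/\theta$. Since $\theta\le\cE(f)/\log N\le Ca/\log(1/a)$, we have $\theta\log(e/\theta)\le Ca$. This bounds $\theta+\ent(\theta)$, and also $\theta\KL(\nu_1)\le\cE(f)+\theta\log(1/\theta)$.
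\end{proof}

\subsection{Two graphs with coupled positions}

The next lemma is proved by comparing densities pointwise, as in the information spectrum method \cite{Han}.

\begin{lemma}\label{lem:two}
Let $(y,y')$ have density $F$ with respect to the product of its marginals. Let $X=X(y)$ and $X'=X'(y')$ take values in $[-1/2,1/2]^E$, where $E$ is finite. Given $(y,y')$, let $A,A'\in\{\pm1\}^E$ have independent entries with means $X,X'$. Let $L,L'$ be the densities of $A,A'$ with respect to the uniform law. Then, for $x>0$, with probability at least $1-5e^{-x}$,
\[
G:=\sum_eX_eX'_e\one_{A_e\ne A'_e}\le\log L(A)+\log L'(A')+2\log F(y,y')+5x .
\]
\end{lemma}

\begin{proof}
Put $L_y(t):=\prod_e(1+t_eX_e)$ and $L(t):=\E_yL_y(t)$, and define $L'_{y'},L'$ likewise. Let $D:=(A+A')/2$. As reference measure for $D$, take its law when $A,A'$ are independent and uniform. Then $L_y(D)$, $L(D)$ and their primed versions are probability densities. The true density of $D$ given $(y,y')$ is
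\[
L_y(D)L'_{y'}(D)\prod_{e:D_e=0}(1-X_eX'_e)\le L_y(D)L'_{y'}(D)\,e^{-G}.
\]
Let $\ell(D)$ and $\ell(A,A')$ be the true marginal densities of $D$ and $(A,A')$.

By Markov's inequality, any probability density exceeds $e^x$ times the true density with probability at most $e^{-x}$. We use this five times.
\begin{itemize}
\item For $D$, we get $L(D)\le e^x\ell(D)$ and $L'(D)\le e^x\ell(D)$.
\item For $(y,y',D)$ and the density $\ell(D)\frac{L_y(D)L'_{y'}(D)}{L(D)L'(D)}$, we get $e^G\ell(D)\le e^xFL(D)L'(D)$.
\item For $(A,A')$, we get $\ell(D)\le e^x\ell(A,A')$.
\item For $(y,y',A,A')$ and the density $\ell(A,A')\frac{L_y(A)L'_{y'}(A')}{L(A)L'(A')}$, we get $\ell(A,A')\le e^xFL(A)L'(A')$.
\end{itemize}
The first three inequalities give $e^G\le e^{3x}F\ell(D)$, and the last two finish the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

By Lemma~\ref{lem:counts} and passing to subsequences, we may assume that $n\Psi\to\infty$ and that $n^2t_4$ is bounded. Then $n\|K\|_\op^2$ is bounded, so Lemma~\ref{lem:local} applies.

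\paragraph{Step 1: Passing to signs.}
We use a ``less noisy'' comparison of channels; see \cite{PW}. Let $c_B:=1/(2\sqrt B)$. Consider the model in which each pair of vertices carries a sign, with mean $c_BK(z_i,z_j)$ under the alternative and mean $0$ under the null. The function
\[
x\mapsto\ent\big(p+\sqrt{p(1-p)}\,x\big)-\ent\big((1+c_Bx)/2\big)
\]
has second derivative at most $-\frac1{2B}+\frac1{3B}<0$ on the convex hull of the range of $K$. Choose the hypothesis by a fair coin. By Jensen's inequality, conditionally on all other observations, replacing one edge by its sign does not increase the mutual information with the coin. We replace the edges one at a time. This mutual information tends to $\log2$ if and only if strong detection is possible, so it suffices to treat the sign model. We rename $c_BK$ as $K$, which changes $\Psi$ by a constant factor.

\paragraph{Step 2: Coupling the positions.}
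Take $a,\theta,\nu_1,\nu_2$ from Lemma~\ref{lem:local}. Since $\nu_2$ is a coupling, $\int H_u^2\nu_2\le h\sigma^2\le1/n$. Hence
\begin{equation}\label{eq:hell}
|H\nu_2(u)|^2\le\int H_u^2(\sqrt{\nu_2}+1)^2\int(\sqrt{\nu_2}-1)^2\le\frac4n\KL(\nu_2)\le\frac{Ca}n .
\end{equation}
Thus $c\Psi a\le C\theta\sqrt{a/n}$. As $\theta\le Ca$, this gives $na\ge c(n\Psi)^2\to\infty$.

Take disjoint vertex sets $V_1,V_2$ of size $m=\lfloor n/2\rfloor$, and draw pairs $u_i=(z_i,z'_i)$ independently as follows. For $j\in V_2$, let $u_j\sim\nu_2$. For $i\in V_1$, with probability $\theta$ put $i$ in a set $M$ and let $u_i\sim\nu_1$. Otherwise draw $u_i$ so that $z_i$ and $z'_i$ each have overall law $\pi$; this is possible because $\theta\nu_1$ is admissible. Generate $A$ from $z$ and $A'$ from $z'$ independently. Each has the law of the alternative on $V_1\cup V_2$.

Let $U:=\sum_{i\in M,\,j\in V_2}H(u_i,u_j)$, and let $U_2$ be the same sum with $H(u_i,u_j)^2$. Then $|\E U|\ge cn^2\Psi a$ and $\E U_2\le n\theta\le Cna$. By \eqref{eq:hell} and Jensen's inequality,
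\[
\Var U\le\E U_2+m^3\theta\int\nu_1(H\nu_2)^2+m^3\theta^2\int\nu_2(H\nu_1)^2\le Cna+Cn^2\theta a+n^2\theta^2\le C(na)^2 .
\]

\paragraph{Step 3: The test.}
Conditionally on $M$, apply Lemma~\ref{lem:two} with $E=M\times V_2$, $y=z_{M\cup V_2}$, $y'=z'_{M\cup V_2}$ and $x=na$. If $\E U<0$, apply it with $-A'$ in place of $A'$. Given $M$ and the positions, $G$ has mean $\frac12(\mathrm{sign}(\E U)\,U-U_2)$ and variance at most $U_2$. So $G\ge cn^2\Psi a-O_\Pb(na)$. Moreover,
\[
\E(\log F)_+\le m\theta\KL(\nu_1)+m\KL(\nu_2)+1\le Cna,\qquad\E[-\log\Pb(M)]=m\ent(\theta)\le Cna .
\]
Let $L_M,L'_M$ be the likelihood ratios, given $M$, of the entries of $A,A'$ in $M\times V_2$. Define
\[
\Lambda:=\sum_M\Pb(M)L_M,\qquad\Lambda':=\sum_M\Pb(M)L'_M .
\]
These are functions of one observed graph, and both have mean one under the null. Keeping only the term of the true $M$ gives
\[
\log\Lambda(A)+\log\Lambda'(A')\ge na\,\big(cn\Psi-O_\Pb(1)\big).
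\]
Since $A$ and $A'$ have the same law, the event $\max(\Lambda,\Lambda')>e^{na}$ has probability at least $1/2-o(1)$ under the alternative. Under the null it has probability at most $2e^{-na}$.

Finally, split the vertices into $k$ blocks of size $\lfloor n/k\rfloor$, where $k\to\infty$ slowly enough that $n\Psi/k\to\infty$. Run this test in every block. The blocks are independent, so rejecting the null when more than $k/4$ blocks reject it achieves strong detection.\qed

\section{Applications and optimality of the range}

\subsection{Proof of Corollary~\ref{cor:cycle}}

Constants here may depend on $D$. We have $K=\sqrt\lambda\,(X-\tau)$, where $X$ is the indicator of distance at most $r$. Thus $h\le\lambda$, $\sigma^2\le\lambda\tau$ and $\|K\|_\op^2\le\lambda\tau^2$. We claim that
\[
\Psi\asymp\lambda\tau/\log(1/\tau).
\]

For the upper bound, take a coupling $\nu$ and split $f=(\nu-1)/2$ at height $\tau^{-1/2}$. The lower part has squared $L^2$ norm at most $C\tau^{-1/2}\KL(\nu)$. The upper part has $L^1$ norm at most $C\KL(\nu)/\log(1/\tau)$. By \eqref{eq:schur}, $|q(f)|\le C\lambda\big(\tau^{3/2}+\tau/\log(1/\tau)\big)\KL(\nu)$.

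For the lower bound, take a maximal set of points with pairwise distances above $r/2$. It has $N\le D^2/\tau$ points, and its Voronoi cells have diameter at most $r$. Let $\nu$ draw $x\sim\pi$ and then draw $x'$ from $\pi$ conditioned on the cell of $x$. Then $\KL(\nu)\le\log N$, and $q(\nu)$ is the squared $L^2$ norm of the cell average of $K$. The diagonal blocks alone contribute at least $\lambda(1-\tau)^2/N$. This proves the claim.

Since $|t_3|\le\lambda^{3/2}\tau^2$ and $t_4\le\lambda^2\tau^3$, we get $n_*\asymp\log(1/\tau)/(\lambda\tau)$.

It remains to check \eqref{eq:dilute}. We may assume $n\tau\lambda\le\log^2n$, because resampling a random fraction of the edges from $\Bern(p)$ lowers $\lambda$ and preserves $\cQ$. Every ball of radius $r$ lies in a ball of radius $2r$ around one of the $N$ points. So $\kappa\le C\lambda n\tau$ by a Chernoff bound, and $h\kappa\le Cn^{-\eps}\log^4n$. Theorem~\ref{thm:main} applies with $\eps/2$.\qed

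\subsection{Proof of Corollary~\ref{cor:sphere}}

In high dimension we estimate $\Psi$ through $K_2$, the kernel that also governs the bounds of \cite{LR,BB}.

\begin{lemma}\label{lem:K2}
If $\int\exp(|K_2|/\Gamma)\le2$, then $\Psi+\sqrt{t_4}\le C\Gamma$.
\end{lemma}

\begin{proof}
We have $\|K\|_\op^2\le\sqrt{t_4}=\|K_2\|_2\le C\Gamma$, so we may assume that Lemma~\ref{lem:local} applies. Write $H\nu_2(x,x')=\ip{K(x,\cdot)}{\mathcal TK(x',\cdot)}$, where the operator $\mathcal T$ with kernel $\nu_2$ is a contraction of $L^2(\pi)$. Let $e_k:=\int K(x,\cdot)^{\otimes k}\,\pi(dx)$. Then
\[
\int(H\nu_2)^k=\ip{e_k}{\mathcal T^{\otimes k}e_k}\le\|e_k\|_2^2=\int K_2^k .
\]
Summing over even $k$ gives $\int\cosh(H\nu_2/\Gamma)\le2$. By Lemma~\ref{lem:DV},
\[
c\Psi a\le\theta\,\Gamma\,\big(\KL(\nu_1)+\log4\big)\le C\Gamma a .\qedhere
\]
\end{proof}

For the corollary, clip the argument of $w$ at $\pm\log n/\sqrt d$. This changes $\cP$, $\cQ$ and $t_3$ by less than any power of $1/n$, and $w$ stays $\ell$-Lipschitz. Complement the graph if $p>1/2$. With constants depending on the bounds for $p$, we now have $h\le C\ell^2\log^2n/d$, so \eqref{eq:dilute} holds.

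Moreover, $\sigma\le C\ell/\sqrt d$ and $\|K(y,\cdot)-K(y',\cdot)\|_2\le C\ell|y-y'|/\sqrt d$. So $K_2(x,\cdot)$ is $C\ell^2/d$-Lipschitz, and it has mean zero. By concentration of measure on the sphere, Lemma~\ref{lem:K2} applies with $\Gamma=C\ell^2d^{-3/2}$. Hence $n\Psi+n^2t_4\to0$, and Theorem~\ref{thm:main} gives the result.\qed

\subsection{Proof of Theorem~\ref{thm:range}}

We use two groups of vertices, one with a surplus of triangles and one with a deficit. Put $h_0:=p/(1-p)$, $\omega:=(nh_0^2)^{1/4}\to\infty$, $d:=\lceil n^2h_0^2\omega\rceil$ and $\beta:=d^{-1/2}$. Let $\pi$ be uniform on $\{\pm1\}\times\{\pm1\}^d$, and let
\[
K\big((s,x),(s',y)\big):=\sqrt{h_0}\ \frac{s+s'}2\,k(x,y),\qquad k(x,y):=\sin(\beta\ip xy).
\]
The corresponding $W$ takes values in $[0,2p]$ and satisfies \eqref{eq:regular}.

With $j=\ip xy$, the operator square of $k$ has kernel
\[
\tfrac12\big[(\cos2\beta)^{(d-j)/2}-(\cos2\beta)^{(d+j)/2}\big],
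\]
which is at most $C|j|/d$ in absolute value. So Lemma~\ref{lem:K2} applies with $\Gamma=Ch_0/\sqrt d=o(1/n)$. Expanding $k$ in the characters of the cube gives
\[
\tr k^3=\operatorname{Im}(\cos^3\beta+i\sin^3\beta)^d\asymp d^{-1/2}.
\]
By symmetry, $K_3((s,x),(s,x))=s\,h_0^{3/2}\tr k^3/4$. Hence $t_3=0$ and $n/n_*\to0$.

Let $G$ consist of two triangles with one common vertex, its center. Then
\[
\E_\cP N_G\asymp n^5\,\E K_3(z_1,z_1)^2\asymp n^5h_0^3/d\asymp n^{5/2}\omega .
\]
We bound the variance by \eqref{eq:var}, using $|K|\le1$ and Jensen's inequality. If $J$ omits the center, integrating the center first gives $V_J\le\int K_2^4\le Cn^{-4}$. If $J$ contains the center, let $j\in\{0,1,2\}$ be the number of triangles not contained in $J$. Integrating one missing vertex from each gives $V_J\le\int K_2^{2j}\le Cn^{-2j}$, and $2j\ge5-|J|$. In all cases $V_J\le Cn^{|J|-5}$. So $N_G$ has variance $O(n^5)$ under both models, and it achieves strong detection.\qed

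\appendix
\section{Existing results}

We use the following two classical inequalities.

\begin{lemma}[Freedman \cite{Freedman}]\label{lem:freedman}
Let $(X_k)$ be a martingale with $X_0=0$. Suppose that, almost surely, its increments are bounded in absolute value by $b$ and the sum of their conditional variances is at most $v$. Then for $x>0$,
\[
\Pb\Big(\max_k|X_k|\ge x\Big)\le2\exp\Big(-\frac{x^2}{2(v+bx)}\Big).
\]
\end{lemma}

\begin{lemma}[Donsker--Varadhan; see \cite{PW}]\label{lem:DV}
For probability measures $P,Q$ and a bounded measurable function $f$,
\[
\E_Pf\le\KL(P\|Q)+\log\E_Qe^f .
\]
\end{lemma}

\end{document}
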